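\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof}. }
\newcommand{\QED}{{\bf Q.E.D.}\medskip}
\begin{document}
\title{\bf LOG PLURICANONICAL SYSTEMS\\ IN ARBITRARY CHARACTERISTIC}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective $n$-fold of general type. The main theorem of Tsuji \cite{ts}, also proved by Hacon--McKernan \cite{hm} and Takayama \cite{ta}, says that $|mK_X|$ is birational for all $m$ beyond a bound depending only on $n$. Hacon, McKernan and Xu \cite[Theorem 1.3]{hmx2} extended uniform birationality to log canonical pairs. These proofs use vanishing theorems, resolution of singularities, and the fact that a subvariety through a very general point of $X$ is of general type. In positive characteristic the first and the third are false.
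\medskip

\noindent{\bf Problem}
Does uniform birationality hold over every algebraically closed field, with a bound independent of the characteristic?
\medskip

For smooth surfaces the answer is due to Ekedahl \cite{ek}; for pairs of dimension two see Alexeev \cite{al} and Hacon--Kov\'acs \cite{hk}. For threefolds there are partial results, such as \cite{zh}. The recent extension of Tsuji's theorem to Iitaka fibrations \cite{oa} is in characteristic zero. We solve the problem in all dimensions, and for all log canonical pairs.

\begin{theorem}\label{main}
Let $n$ be a positive integer and let $\mathcal I\subset[0,1]$ satisfy the descending chain condition. There is an integer $\nu=\nu(n,\mathcal I)$ with the following property. Let $k$ be an algebraically closed field of any characteristic, and let $(X,\Delta)$ be a projective log canonical pair of dimension $n$ over $k$, with coefficients in $\mathcal I$ and $K_X+\Delta$ big. Then $|\lfloor m(K_X+\Delta)\rfloor|$ defines a birational map for every $m\geq\nu$.
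\end{theorem}

\begin{theorem}\label{volume}
Every pair as in Theorem \ref{main} satisfies $\vol(K_X+\Delta)\geq\nu^{-n}$.
\end{theorem}

Log canonical means here that $X$ is normal, $K_X+\Delta$ is $\R$-Cartier, and every prime divisor over $X$ has nonnegative log discrepancy. No resolution of singularities and no minimal model is assumed to exist. In particular we do not use the results on resolution in positive characteristic announced in \cite{js}. The proof does not give an explicit $\nu$, and we do not prove that the volumes satisfy the descending chain condition.

We keep Tsuji's plan of taking the least $m$ for which the system is birational and comparing $X$ with varieties of bounded degree. It is carried out in three steps.

First, differentiation of sections gives a fibration whose generic fibre has bounded degree and whose base directions are very positive. This follows Ein--K\"uchle--Lazarsfeld \cite{ekl} and Hwang--Keum \cite{hwk}. We differentiate on $X$ itself as well as in the parameter, which controls inseparability.

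Second, the log canonical divisor of the generic fibre is uniformly big. This rests on a finiteness theorem for log discrepancies (Theorem \ref{min}), which takes the place of resolution. We measure log discrepancies of real valuations by the Cartier operator, following Cascini--Musta\c t\u a--Schwede and Canton \cite{ca}; see also Temkin \cite{te}. The proof adjoins one variable at a time. Inductions of this shape occur in Kedlaya \cite{ke} and, in characteristic zero, in Jiao's projection method as presented in \cite{bdy}.

Third, the positivity is carried from the fibre to $X$. The ideas behind this step are Schwede's $F$-adjunction \cite{sc}, the Frobenius--Seshadri constants of \cite{ms}, and Shokurov's use of Diophantine approximation for saturated algebras \cite{sh}.

Section 2 collects properties of the Cartier operator. Section 3 proves the finiteness theorem, and Section 4 proves Theorems \ref{main} and \ref{volume}. Section 5 gives an application to automorphism groups. Two technical lemmas are proved in the Appendix.

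Unless stated otherwise, $k$ is algebraically closed of characteristic $p>0$, fields are finitely generated over $k$, and $q=p^e$. Valuations are real and trivial on $k$. A valuation is {\em divisorial} if it is a positive multiple of $\ord_E$ for a prime divisor $E$ on a normal model.

\section{The Cartier operator and log discrepancies}

\subsection{Log discrepancy of a form}

Let $L$ have transcendence degree $n$ over $k$, and let $0\ne\omega\in\Omega^n_{L/k}$. The Cartier operator $\mathcal C$ gives an additive surjection
\[
\phi=\phi_\omega:L\to L,\qquad \phi(g)=\mathcal C(g\omega)/\omega,\qquad \phi(h^pg)=h\phi(g).
\]
Let $h_1,\dots,h_n$ be a separating transcendence basis and $\theta=\bigwedge dh_i/h_i$. The monomials $h^\alpha$ with $0\le\alpha_i<q$ (we write $\alpha<q$) form a basis of $L$ over $L^q$, and $\phi_\theta^e(\sum g_\alpha^qh^\alpha)=g_0$.

\begin{definition}
For a valuation $v$ of $L$ we set
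\[
A_v(\omega)=\frac1{p-1}\sup\{v(g)\mid\phi_\omega(g)=1\}\in\R\cup\{+\infty\}.
\]
\end{definition}
Since $\phi_{u\omega}(g)=\phi_\omega(ug)/u$ and $\phi(g/\phi(g)^p)=1$, we have
\begin{equation}\label{basic}
A_v(u\omega)=A_v(\omega)+v(u),\qquad v(\phi^eg)\ge \frac{v(g)}q-\Bigl(1-\frac1q\Bigr)A_v(\omega).
\end{equation}
Note also that
\begin{equation}\label{iter}
\phi(g)=1\quad\Longrightarrow\quad\phi^e(g^{(q-1)/(p-1)})=1.
\end{equation}
A family $(g_i)$ is {\em orthogonal} over a subfield if $v(\sum c_ig_i)=\min v(c_ig_i)$ for all $c_i$ in that subfield.

\begin{lemma}\label{div}
{\rm(cf.\ \cite{ca,ds})} If $v=\ord_E$, then $L$ has an orthogonal basis over $L^q$, and $A_v(\omega)=\ord_E\omega+1$. Conversely, a nontrivial discrete valuation with $A_v(\omega)<\infty$ is divisorial.
\end{lemma}
\pf Take for $h_1$ a uniformizer, and for $h_2,\dots,h_n$ lifts of a separating basis of $k(E)$. The $h^\alpha$, $\alpha<q$, are orthogonal. Hence $A_v(\theta)=0$, and $\theta$ has a simple pole along $E$.

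For the converse, every $L^p$-linear functional on $L$ has the form $g\mapsto\phi(ug)^p$, so it is bounded on the valuation ring $O_v$. Thus $O_v$ is finite over $O_v^p$, hence free of rank $p^n$. The residue field then has degree $p^{n-1}$ over its $p$-th powers, so its transcendence degree is $n-1$. \QED

The next lemma is proved in Section 6.1.

\begin{lemma}\label{dense}
Let $w$ be a valuation of $L$ with $A_w(\omega)<\infty$, extending a divisorial valuation $\zeta$ of a subfield. Let $H\subset L^*$ be finite and $\eps>0$. There is a divisorial extension $w'$ of $\zeta$ with $|w'-w|<\eps$ on $H$ and $A_{w'}(\omega)<A_w(\omega)+\eps$.
\end{lemma}

\subsection{Production of sections}

Let $X$ be a normal projective model of $L$ and $K_X=\dv\omega$. For a Weil $\R$-divisor $G$ put $H^0(G)=\{g\in L\mid\dv g+G\ge0\}$, and write $G_E$ for the coefficient of $E$. Put $L^*_\Q=L^*\otimes\Q$. For $u\in L^*_\Q$ we fix a presentation $u=g^c$ with $g\in L^*$, $c\in\Q^*$, and set $u^{[q]}=g^{\lfloor cq\rfloor}$. We call $G$ {\em big} if some $G+\dv u$ is the sum of an ample $\Q$-divisor and an effective divisor. We can then make $G+\dv u$ effective, with support containing any given divisor.

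\begin{lemma}\label{round}
Let $M$ be an integral divisor and $b\in L^*$. Suppose that $M-K_X-G+\dv u$ is effective and that its support contains those of $M$, $K_X$, $G$ and $\dv b$. Then $\phi^e(u^{[q]}bH^0(qG))\subset H^0(M)$ for $q\gg0$.
\end{lemma}
\pf By (\ref{basic}), an element of the left side has order $>-M_E-1$ along every prime divisor $E$. \QED

\begin{lemma}\label{bir}
Let $M,M'$ be integral divisors. If $|M|$ defines a generically finite separable map and $M'-K_X-(n+1)M$ is big, then $|M'|$ is birational.
\end{lemma}
\pf We may assume that $H^0(M)$ contains $1$ and a separating basis $x_1,\dots,x_n$. Let $(b_i)$ be a basis of $L$ over $k(x)$. By Lemma \ref{round}, for suitable $u$ and large $q$, the space $H^0(M')$ contains $\phi^e(u^{[q]}b_ix^\alpha)$ whenever $|\alpha|\le(n+1)q$. Those with $\alpha<q$ span $L$ over $k(x)$, and their products with each $x_j$ also belong to $H^0(M')$. So the ratios of sections generate $L$. \QED

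\subsection{Norms}

A $k$-subalgebra $B$ with fraction field $L$ is called {\em simple} if $\phi(B)\subset B$ and no nonzero prime $\mathfrak p$ satisfies $\phi(\mathfrak p)\subset\mathfrak p$. A smooth affine algebra on which $\omega$ generates the canonical module is simple, because it is strongly $F$-regular. Localizations of simple algebras are simple.

A {\em norm} is a function $\psi:B\to\R\cup\{\infty\}$ with $\psi(k^*)=0$, $\psi(0)=\infty$, and
\[
\psi(g+h)\ge\min(\psi(g),\psi(h)),\qquad\psi(gh)\ge\psi(g)+\psi(h),
\]
such that $\hat\psi(g)=\lim\psi(g^N)/N$ is finite for $g\ne0$. We say that $\psi$ has {\em level} $a$ if
\[
\psi(\phi^eg)\ge\psi(g)/q-a-o(1)\qquad(q\to\infty),\quad\text{uniformly in }g.
\]

\begin{lemma}\label{peak}
Let $\psi$ be a norm of level $a$ on a simple algebra $B$. The set of valuations $v\ge\psi$ with $A_v(\omega)\le a$ is compact. For each $0\ne f\in B$ it contains a $v$ with $v(f)=\hat\psi(f)$ and the following property.
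\begin{itemize}
\item[\rm(P)] For every finite $H\subset L^*$ and $\eps>0$ there is $y\in L^*$ such that $yh\in B$ and $\hat\psi(yh)\ge v(yh)-\eps$ for all $h\in H\cup\{1\}$.
\end{itemize}
In particular $\hat\psi$ also has level $a$.
\end{lemma}
\pf The semivaluations $w\ge\psi$ on $B$ form a nonempty compact space $\Sigma$, and $\hat\psi=\min_\Sigma w$ \cite[Theorems 1.2.1 and 1.3.1]{be}. Call a nonempty closed $\Sigma'\subset\Sigma$ {\em exposed} if, for any finitely many $h\in B$ and reals $c_h<\min_{\Sigma'}w(h)$, there are $y\in B$ and $c\in\R$ with
\[
w(y)\le c\ \text{ on }\Sigma',\qquad\hat\psi(yh)\ge c+c_h .
\]
The space $\Sigma$ is exposed, and by compactness so is the intersection of a chain of exposed sets.

Suppose that $\Sigma'$ is exposed and $c_0=\min_{\Sigma'}w(g)$ is finite. Then the subset $\Sigma''$ where $w(g)=c_0$ is exposed. Indeed, if $c_h<\min_{\Sigma''}w(h)$, then $Nc_0+c_h<\min_{\Sigma'}w(g^Nh)$ for $N\gg0$. We take $y$ for these data and use $yg^N$. Consequently a minimal exposed subset of $\{w(f)=\hat\psi(f)\}$ is a single point $v$.

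Let $g\in B$ and $g'=\phi(g)$, with $v(g')<\infty$. Let $c<v(g)$ and $\eps>0$. Choose $y$ with $v(y)<\infty$ such that, for $y_1=yg'^p$,
\[
\hat\psi(yg)\ge v(y)+c,\qquad\hat\psi(y_1)\ge v(y_1)-\eps .
\]
With $l=(q-1)/(p-1)$, (\ref{iter}) gives $\phi^e(y_1^{q-l}(yg)^l)=y_1$. Letting $q\to\infty$ we get
\[
v(y_1)\ge\psi(y_1)\ge v(y_1)+\frac{c-pv(g')}{p-1}-\eps-a .
\]
Hence $v(g)\le pv(\phi g)+(p-1)a$ for all $g\in B$. These inequalities define a closed subset of $\Sigma$. The kernel of any of its members is a $\phi$-stable prime, hence zero. So this subset consists exactly of the valuations $v\ge\psi$ with $A_v(\omega)\le a$. Property (P) follows by clearing the denominators of $H$, and the last assertion follows from (\ref{basic}). \QED

\section{A finiteness theorem for log discrepancies}

\subsection{Frames}

\begin{definition}
A {\em frame} of dimension $d$ and size $V$ consists of an extension $L/L_0$, a nonzero top form $\omega$ of $L/k$, and $L_0$-subspaces $1\in B_0\subset B_1\subset\cdots\subset L$ with $B_iB_j\subset B_{i+j}$, such that
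\begin{enumerate}
\item $B=\bigcup B_j$ has fraction field $L$, and $B_1$ contains a given transcendence basis $y_1,\dots,y_d$ of $L/L_0$;
\item $\limsup_j j^{-d}\dim_{L_0}B_j\le V$;
\item $\phi(B)\subset B$ and $\deg\phi(g)\le(\deg g)/p+V$, where $\deg g=\min\{j\mid g\in B_j\}$.
\end{enumerate}
A frame also carries {\em test functions} $f_1,\dots,f_r$ on valuations, $1\le r\le V$, of the form
\[
f_i(w)=\min_{u\in W_i}w(u)-\min_{u\in W_i'}w(u).
\]
Here $W_i,W_i'$ are nonempty sets of at most $V$ nonzero elements of $B_V$, and we require $f_1(w)\ge\max(0,-w(y_1),\dots,-w(y_d))$.
\end{definition}

In this section ``bounded'' means bounded in terms of $d$ and $V$ only. In particular no bound depends on $p$. Put $L_j=L_0(y_1,\dots,y_j)$. Note that $\deg\phi^e(g)\le(\deg g)/q+2V$. The following operations keep the size bounded.

(a) If $d\ge1$, the spaces $L_1B_j$ form a frame of dimension $d-1$ over $L_1$. Indeed $(j+1)\dim_{L_1}L_1B_j\le\dim_{L_0}B_{2j}$, and $L_1=\sum_{i<p}L_1^pL_0y_1^i$.

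(b) We may invert a nonzero $f\in B_c$, with $c$ bounded, by using the spaces $f^{-j}B_{(c+1)j}$. For condition 3, write $\phi(f^{-j}g)=f^{-i}\phi(f^{pi-j}g)$ with $i=\lceil j/p\rceil$.

(c) We may make $B$ simple. Choose a finitely generated $k$-subalgebra $B'\subset B$ with fraction field $L$, and $0\ne c_0\in B'$ such that $B'[1/c_0]$ is smooth with generator $\omega$. Every nonzero $\phi$-stable prime of $B$ contains $c_0$. Let finitely many $b_i\in B$ span $L$ over $L_d$. The elements $ab_iy^\alpha$ with $a\in L_0$ and $\alpha<q$ span $L$ over $L^q$. So some $f=\phi^e(c_0ab_iy^\alpha)$ is nonzero. It lies in every nonzero stable prime, and its degree is bounded if $q\gg0$. We invert it.

Thus we may assume that $B$ is simple and that the elements of $W_i,W_i'$ have their inverses in $B_V$.

\subsection{Valuations on a line}

Let $\zeta$ be a divisorial valuation of $L_0$ with value group $\frac1N\Z$, $N$ a positive integer. We recall MacLane's description of its extensions to $L_0(y)$; see \cite{ml,fgmn}. They are arranged in {\em rays}, each obtained by augmenting along one key polynomial.

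A ray of degree $m$ has a monic key polynomial $Q$ of degree $m$, a basis $a_1,\dots,a_m$ of the polynomials of degree $<m$, and an origin $\beta_0$. We have $\beta_0=-\infty$ exactly when $m=1$. The ray consists of valuations $z_\beta$, for real $\beta\ge\beta_0$. They satisfy $z_\beta(Q)=\beta$, the values $z_\beta(a_i)$ do not depend on $\beta$, and the $a_iQ^\alpha$ are orthogonal over $L_0$. Moreover:
\begin{itemize}
\item[(R1)] The values of the nonzero polynomials of degree $<m$ form a group $\frac1{N'}\Z$ with $N'\le mN$. It contains $\beta_0$ if $m>1$. By the {\em denominator} of a rational $\beta$ we mean that of $N'\beta$.
\item[(R2)] The divisorial extensions of $\zeta$ are the $z_\beta$ with $\beta>\beta_0$ rational. If $m>1$, then $z_{\beta_0}$ is such a point on a ray of smaller degree.
\item[(R3)] Let $w$ extend $\zeta$, with $w(Q)=\beta>\beta_0$. If $\beta$ is irrational, then $w=z_\beta$. If $w$ is divisorial and $\beta$ has denominator $b>1$, then $w$ is reached from $z_\beta$ by going up finitely many rays of degree $\ge b$, each from its origin to a rational point.
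\end{itemize}

\subsection{Existence of minimizers}

Fix a frame, a valuation $\zeta$ of $L_0$ as above, and integers $n_0,\dots,n_r$. For an extension $w$ of $\zeta$ to $L$ put
\[
\Psi(w)=\max\{A_w(\omega)-n_0,\ |f_1(w)-n_1|,\dots,|f_r(w)-n_r|\}\ \ge0 .
\]
If $w$ is divisorial, then $\Psi(w)$ belongs to its value group.

\begin{theorem}\label{min}
There is a positive integer $M=M(d,V)$ such that $\Psi$ attains its minimum at a divisorial valuation $v$ with the following properties.
\begin{enumerate}
\item The ramification index of $v$ over $\zeta$ divides $M$.
\item For $1\le j\le d$, $v|_{L_j}$ lies on a ray over $v|_{L_{j-1}}$ whose key polynomial $Q_j$ satisfies
\[
v(Q_j)-w(Q_j)\le M(\Psi(w)-\Psi(v))
\]
for every $w$ that agrees with $v$ on $L_{j-1}$ and has $w(Q_j)$ sufficiently close to $v(Q_j)$.
\end{enumerate}
\end{theorem}

We use induction on $d$. For $d=0$ there are finitely many extensions, all divisorial, and $[L:L_0]\le V$. Let $d\ge1$. For a divisorial extension $z$ of $\zeta$ to $L_1$, let $\Phi(z)$ be the minimum of $\Psi$ over the extensions of $z$. It exists by (a) and the induction hypothesis. Let $M_1$ be the constant given by that hypothesis.

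\begin{lemma}\label{lip}
Let $\beta,\beta'$ be rational points of a ray of degree $m$. Then
\[
\Phi(z_{\beta'})\le\Phi(z_\beta)+Cm^{-1/d}|\beta-\beta'| .
\]
Here $C$ is bounded if $\beta'<\beta$, and depends only on $d,V,m$ if $\beta'>\beta$.
\end{lemma}
\pf Let $Q$ be the key polynomial. Put $Y_1=Q$ if $\beta'<\beta$. Otherwise invert $Q$ by (b) and put $Y_1=Q^{-1}$. Take $v,Q_2,\dots,Q_d$ from the induction hypothesis over $z_\beta$, and put $Y_j=Q_j$ for $j\ge2$. For $s\ge0$ define a norm on $L_jB$ by
\[
\psi^j_s(g)=\sup\Bigl\{\min_i\,\bigl(v(c_ih_i)-s\deg h_i\bigr)\ \Big|\ g=\sum c_ih_i,\ c_i\in L_j,\ h_i\in B\Bigr\}\le v(g).
\]
Put $\ell^j_s=v-\hat\psi^j_s$. A valuation $w\ge\psi^j_s$ agrees with $v$ on $L_j$, and satisfies $|f_i(w)-f_i(v)|\le2Vs$.
\smallskip

{\bf Step 1.} By (\ref{basic}), $\psi^0_s$ has level $A_v(\omega)+2Vs$. Put $B_{-1}=0$ and $v_i(g)=\sup_{h\in B_{i-1}}v(g-h)$. Then
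\[
\psi^0_s(g)=\min_{0\le i\le\deg g}(v_i(g)-si).
\]
The inequality $\le$ is clear. For $\ge$, choose $h_i\in B_{i-1}$ with $v(g-h_i)-si$ at least the right side, take $h_{\deg g+1}=g$, and write $g=\sum(h_{i+1}-h_i)$. It follows that $s\mapsto\ell^0_s(Y_1)$ is convex, Lipschitz, and zero at $s=0$.

Let $T>0$, and suppose that $\ell^0_s(Y_1)\le Ts$ for some $s>0$, hence for all smaller $s$. In Steps 2 and 3 we show that
\begin{equation}\label{thin}
m\le CT(T+1)^{d-1}.
\end{equation}

{\bf Step 2.} Put $T_1=T$. We claim that for small $s$ and $2\le j\le d$,
\begin{equation}\label{loss}
\ell^{j-1}_s(Y_j)\le T_js,\qquad T_j=C(T+1).
\end{equation}
Suppose that $\hat\psi_s^{j-1}$ has level $a$, where $j\ge1$. Let $a_i$ be the basis attached to the ray of $v|_{L_j}$. The initial forms of the elements $ca_iY_j^\alpha$, with $c\in L_{j-1}$ and $0\le\alpha<q$, span the graded field of $L_j$ over its $q$-th powers. By Lemma \ref{div}, some of them form an orthogonal basis $(e_\iota)$ of $L_j$ over $L_j^q$. They satisfy
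\[
\ell_s^{j-1}(e_\iota)\le q\,\ell_s^{j-1}(Y_j)+O(1).
\]
Define $\chi(g)$ as the supremum of $\min_i(v(c_i)+\hat\psi_s^{j-1}(h_i))$ over all expressions $g=\sum c_ih_i$ with $c_i\in L_j$ and $h_i\in L_{j-1}B$. Then $\psi^j_s\le\chi\le\hat\psi^j_s$. For $c=\sum c_\iota^qe_\iota$ we have $\phi^e(ch)=\sum c_\iota\phi^e(e_\iota h)$. So $\chi$ has level $a+\ell^{j-1}_s(Y_j)$. By Lemma \ref{peak} the same is true of $\hat\chi=\hat\psi^j_s$.

Now let $j\ge2$ and assume (\ref{loss}) for smaller indices. Then $\hat\psi^{j-1}_s$ has level $A_v(\omega)+C(T+1)s$. Lemma \ref{peak} gives a valuation $w$, equal to $v$ on $L_{j-1}$, with
\[
v(Q_j)-w(Q_j)=\ell^{j-1}_s(Q_j),\qquad\Psi(w)\le\Psi(v)+C(T+1)s .
\]
The first quantity tends to $0$ with $s$, because $Q_j$ is the product of an element of $L_{j-1}$ and an element of $B$. Property 2 of $v$ now gives (\ref{loss}).
\smallskip

{\bf Step 3.} Fix such an $s>0$. Call a family $(g_i)$ {\em $\vartheta$-independent} over $L_j$ if
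\[
v\Bigl(\sum c_ig_i\Bigr)\le\min v(c_ig_i)+\vartheta\qquad(c_i\in L_j).
\]
Such a family stays linearly independent if each $g_i$ is changed by an element of value $>v(g_i)+\vartheta$.

Let $D$ be a large integer and $D_j=5^{d-j}D$. Starting from $\mathcal G_d=\{1\}$, we construct families $\mathcal G_j\subset B_{D_j}$ that are $sD_j$-independent over $L_j$. Given $\mathcal G_j$, consider the products
\[
G=g\,a_iY_j^\alpha,\qquad g\in\mathcal G_j,\quad 0\le\alpha\le D_j/T_j,
\]
and let $N_j$ be their number. They are $sD_j$-independent over $L_{j-1}$. By (\ref{loss}), $\psi_s^{j-1}(G)>v(G)-3sD_j$ when $D$ is large. Thus $G=\sum c_ih_i$ with $c_i\in L_{j-1}$ and
\[
v(c_ih_i)\ge v(G)-3sD_j+s\deg h_i .
\]
The terms with $\deg h_i>4D_j$ have value $>v(G)+sD_j$. Let $\mathcal H\subset B_{4D_j}$ be the finite set of the other $h_i$, scaled by $L_0^*$ so that $0\le v(h_i)<1$.

For an $L_{j-1}$-subspace $S$, put $v(h,S)=\sup_{h'\in S}v(h-h')$. If $v(h,S)>4sD_j+1$ for all $h\in\mathcal H$, then $v(G,S)>v(G)+sD_j$ for every $G$. Hence $\dim S\ge N_j$.

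Choose $h_1,\dots,h_{N_j}\in\mathcal H$ successively, so that $h_l$ minimizes $v(\,\cdot\,,S_l)$, where $S_l$ is the span of its predecessors. Each minimum is at most $4sD_j+1$. As $v$ is discrete, there is $h_l^*\in h_l+S_l$ with $v(h_l^*)=v(h_l,S_l)$. The $h_l^*$ are orthogonal. By the minimality at each stage, the unitriangular matrix expressing the $h_l$ through the $h_l^*$ has entries of value $\ge0$. So the $h_l$ are $(4sD_j+1)$-independent over $L_{j-1}$, and we take them for $\mathcal G_{j-1}$.

At $j=1$ there are $m$ elements $a_i$. Therefore
\[
\frac{mD^d}{T_1\cdots T_d}\le\#\mathcal G_0\le\dim_{L_0}B_{5^dD}.
\]
Letting $D\to\infty$ proves (\ref{thin}).
\smallskip

{\bf Step 4.} By (\ref{thin}), $\ell^0_s(Y_1)\ge sm^{1/d}/C$ for all $s$. Put $s_1=Cm^{-1/d}|\beta-\beta'|$. For an irrational $\beta''$ between $\beta$ and $\beta'$, there is $s\le s_1$ with $\ell^0_s(Y_1)=|\beta-\beta''|$. Lemma \ref{peak} gives a valuation $w\ge\psi^0_{s_1}$ with $w(Q)=\beta''$ and $A_w(\omega)\le A_v(\omega)+2Vs_1$. By (R3) it extends $z_{\beta''}$.

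Let $\beta''\to\beta'$. By the compactness in Lemma \ref{peak}, we obtain an extension $w$ of $z_{\beta'}$ with $\Psi(w)\le\Psi(v)+2Vs_1$. \QED

\noindent{\bf Proof of Theorem \ref{min}}.
On a ray, write $\Phi(\beta)=\Phi(z_\beta)$. If $\beta$ has denominator $b$, then $M_1N'b\,\Phi(\beta)$ is an integer. This has two consequences.

If $N'\beta$ and $N'\beta'$ are Farey neighbours, then $|\beta-\beta'|=1/(N'bb')$. So the difference quotient of $\Phi$ between them lies in $M_1^{-1}\Z$.

If $N'\beta$ is the mediant of the neighbours $N'\beta'$ and $N'\beta''$, then $b=b'+b''$. The difference quotients on the two sides of $\beta$ differ by
\[
bN'\bigl(b'\Phi(\beta')+b''\Phi(\beta'')-b\Phi(\beta)\bigr)\in bM_1^{-1}\Z .
\]
Any two rationals are joined by a monotone chain of Farey neighbours. Hence Lemma \ref{lip} gives bounded integers $m^*,b^*\ge1$ such that:
\begin{itemize}
\item[(i)] on a ray of degree $>m^*$, $\Phi$ is nondecreasing;
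\item[(ii)] on a ray of degree $\le m^*$, $\Phi$ is affine, with slope in $M_1^{-1}\Z$, between consecutive points of denominator $\le b^*$.
\end{itemize}
By (i), (ii) and (R2), any divisorial $z$ can be replaced, without increasing $\Phi$, by a point of denominator $\le b^*$ on a ray of degree $\le m^*$. The values of $\Phi$ at such points lie in a discrete subset of $\R_{\ge0}$. So $\Phi$ has a minimum. By Lemma \ref{dense} it is the minimum of $\Psi$.

Choose a ray of least degree containing a minimizer; its degree is $\le m^*$. By (R2) its origin is not a minimizer. If the degree is $1$, then $\Phi\to\infty$ as $\beta\to-\infty$, by the condition on $f_1$. So the ray has a least minimizer $\beta>\beta_0$. Its denominator is $\le b^*$, and the slope on its left is $\le-1/M_1$.

Let $Q_1$ be the key polynomial, and take $v,Q_2,\dots,Q_d$ from the induction hypothesis over $z_\beta$. Property 1 holds by (R1). It remains to prove property 2 for $j=1$.

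By Lemma \ref{dense} we may assume that $w$ is divisorial, with $\beta'=w(Q_1)<\beta$. If $\beta'$ is close to $\beta$, its denominator exceeds $m^*$. Then (R3) and (i) give
\[
\Psi(w)\ge\Phi(w|_{L_1})\ge\Phi(\beta')\ge\Psi(v)+(\beta-\beta')/M_1 .
\]
\QED

\subsection{A gap theorem}

Consider a frame over a field $\kappa$. A valuation is called {\em horizontal} if it is trivial on $\kappa$. For $c\in\R^r$ put $\Lambda_c(w)=A_w(\omega)+\sum c_if_i(w)$.

\begin{theorem}\label{gap}
Let $\mathcal I\subset[0,1]$ satisfy the descending chain condition. There is $\eps=\eps(d,V,\mathcal I)>0$ with the following property. Let $\mathcal E$ be a set of horizontal prime divisors, and let $b_E\in\mathcal I$ for $E\in\mathcal E$. Suppose that some $c$ with $c_1<0$ satisfies
\[
\Lambda_c(w)\ge0\ \text{ for all horizontal divisorial }w,\qquad\Lambda_c(\ord_E)\ge1-b_E\ \ (E\in\mathcal E).
\]
Then some $c$ with $c_1\le-\eps$ satisfies these inequalities, the first of them for all horizontal valuations.
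\end{theorem}
\pf Consider the cone
\[
\Gamma=\{(a,f_1(w),\dots,f_r(w))\mid w\text{ horizontal},\ A_w(\omega)\le a\}\subset\R^{r+1}.
\]
Adjoin a variable $\tau$. We get a frame of bounded size for $L(\tau)/\kappa(\tau)$, with the form $\omega'=\omega\wedge d\tau/\tau$. Its operator is $\sum g_i\tau^i\mapsto\sum\phi(g_{pi})\tau^i$. So Gauss extensions preserve the log discrepancy, and restriction to $L$ does not increase it. Apply Theorem \ref{min} with $\zeta=\ord_\tau$.

Suppose that a lattice point $(n_0,\dots,n_r)$ has distance $<1/M$ from $\Gamma$ in the supremum norm. Then $\min\Psi<1/M$, so $\min\Psi=0$. Thus the point lies in $\Gamma$, and it comes from a divisorial or trivial valuation.

We continue with a Dirichlet argument, as in \cite{la}. Let $R=(2M)^{r+1}+1$, and let $x\in\Gamma$ be a lattice point with $|x|>R$. By the pigeonhole principle, some lattice point $x'$ is within $1/(2M)$ of $ix/R$, where $0<i<R$. Then $x'$ and $x-x'$ lie in $\Gamma$ and are shorter than $x$. So every lattice point of $\Gamma$ is a sum of the lattice points $x_1,\dots,x_J$ of $\Gamma$ of length $\le R$. Every point of $\Gamma$ has arbitrarily large multiples within $1/(2M)$ of the lattice. Hence a linear form that is nonnegative at the $x_l$ is nonnegative on $\Gamma$.

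Regard $\Lambda_c$ as a linear form on $\R^{r+1}$. The first condition, for divisorial or for all valuations, is now equivalent to $\Lambda_c(x_l)\ge0$ for all $l$. The second reads $\sum_l\nu_{E,l}\Lambda_c(x_l)\ge1-b_E$, with $\nu_E\in\mathbf N^J$. Given the first condition, the second depends only on the upward closed set $U\subset\mathbf N^J\times\mathcal I$ generated by the $(\nu_E,b_E)$.

Suppose there is a sequence of examples in which the supremum of the admissible $-c_1$ tends to $0$. We may assume that $r$ and $x_1,\dots,x_J$ are the same in all of them. In a finite product of well-ordered sets, every infinite sequence of upward closed subsets has an infinite subsequence $U_1\supset U_2\supset\cdots$. This holds because such a product is better-quasi-ordered \cite{nw,mar}; for $\mathbf N^J$ see \cite{mac}. A solution $c$ for $U_1$ is a solution for every $U_i$, a contradiction. \QED

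\section{Proof of Theorems 1.1 and 1.2}

We may assume that $0,1\in\mathcal I$. Put $D=K_X+\Delta$, and let $S$ be the reduced divisor $\Supp\Delta$. Let $m_0$ be the least positive integer such that $|\lfloor m_0D\rfloor|$ is birational, and let $P_0$ be a member of this system.

Choose $x_1,\dots,x_{n+1}\in H^0(P_0)$ that generate $L=k(X)$, with $x_1,\dots,x_n$ a separating basis. Put
\[
x_0=1,\qquad\omega=dx_1\wedge\dots\wedge dx_n,\qquad K_X=\dv\omega,\qquad\phi=\phi_\omega .
\]
Write $P_0=\lfloor m_0D\rfloor+\dv s_0$. The Jacobian of $x_0,\dots,x_n$ shows that $K_X+(n+1)P_0\ge0$. We set
\[
P=(n+2)P_0+K_X+S,\qquad R_\lambda=H^0(\lambda P),\qquad R=\bigcup_\lambda R_\lambda .
\]
Then $P\ge P_0+S$ and $P\ge K_X$, and $\Supp P$ contains $\Supp K_X$. So $s_0^{\pm1}\in R$. With $m=(n+2)m_0+1$ and $\Theta=(n+2)\lfloor m_0\Delta\rfloor+S$, we have
\begin{equation}\label{theta}
P\sim mK_X+\Theta,\qquad\Theta\ge0,\qquad\Theta\ge m\Delta-(n+2)S .
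\end{equation}

\subsection{Differential operators}

Let $\partial^{(\alpha)}$ be the Hasse derivatives with respect to $x_1,\dots,x_n$, and put $c=4n+3$.

\begin{lemma}\label{diff}
We have $\partial^{(\alpha)}R_\lambda\subset R_{\lambda+c|\alpha|}$ and $\phi(R_\lambda)\subset R_{\lambda/p+2}$.
\end{lemma}
\pf The second inclusion follows from (\ref{basic}). For the first, let $E$ be a prime divisor and $b=P_E$. If $b=0$, then $x_1,\dots,x_n$ are \'etale coordinates at $E$, and there is nothing to prove.

Let $b\ge1$. Take \'etale coordinates $y$ and a uniformizer $\pi$ at $E$. The Taylor coefficients $x_\beta$ of $x$ with respect to $y$ have order $\ge-b-|\beta|$. The Jacobian matrix $J$ satisfies $\ord_E\det J\le b$, so the entries of $J^{-1}$ have order $\ge-2nb$. With $a=(2n+3)b$, the equation $x(y+\pi^aY)=x+T$ becomes
\[
Y+\sum_{|\beta|\ge2}\pi^{a(|\beta|-1)}J^{-1}x_\beta Y^\beta=\pi^{-a}J^{-1}T .
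\]
The left side has coefficients in $\mathcal O_{X,E}$. So the solution $Y$ has entries in $\mathcal O_{X,E}[[\pi^{-cb}T]]$. Substituting it in $g(y+\pi^aY)$ gives $\ord_E\partial^{(\alpha)}g\ge\ord_Eg-cb|\alpha|$. \QED

\subsection{Construction of a fibration}

Let $\mathbf K$ be an algebraically closed field of infinite transcendence degree over $k$. Let $U\subset X\setminus\Supp P$ be a nonempty smooth affine open set. For $t\ge1$ and a point $\eta\in U(\mathbf K)$ generic over $k$, let $Z_t(\eta)\subset U_{\mathbf K}$ be the common zero set of all
\[
\sigma\in R_\lambda\otimes_k\mathbf K\quad(\lambda=1,2,\dots)\qquad\text{with}\quad\mult_\eta\sigma>t\lambda .
\]
Its dimension $d(t)$ at $\eta$ does not depend on $\eta$, and it is nondecreasing in $t$.

We shall attach to each $t$ a number $t'>t$, depending only on $t,n,\mathcal I$. We then prove Theorem \ref{main}, with a constant depending also on $t$, under the assumption
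\[
d(t)=d(t')=:d .
\]
This is enough. Indeed, in the sequence $t_0=1$, $t_{i+1}=t_i'$, one of $t_0,\dots,t_n$ satisfies the assumption. From now on ``bounded'' means bounded in terms of $n$ and $t$, and $C$ denotes a bounded constant. Put $a=\lfloor(t'-t)/(1+ct)\rfloor$. We require $a\ge t$.

Let $\eta'\in Z_t(\eta)$ and $0\ne\sigma\in R_\lambda\otimes\mathbf K$, and put $j=\mult_{\eta'}\sigma$. Some derivative of $\sigma$ of order $j$ does not vanish at $\eta'$. By Lemma \ref{diff},
\begin{equation}\label{zero}
\mult_\eta\sigma\le t(\lambda+cj)+j .
\end{equation}
In particular $\mult_\eta\sigma>t'\lambda$ implies $j>a\lambda$. So $Z_t(\eta')\subset Z_{t'}(\eta)$ if $\eta'$ is generic over $k$.

Let $W$ be a $d$-dimensional component of $Z_t(\eta)$ through $\eta$, and let $\eta'$ be a generic point of $W$ over $\overline{k(\eta)}$. Let $W'$ be any $d$-dimensional component of $Z_t(\eta')$ through $\eta'$. The smallest closed set that is defined over $\overline{k(\eta)}$ and contains $W'$ is irreducible. It contains $W$ and lies in $Z_{t'}(\eta)$, so it has dimension $d$. Hence $W'=W$.

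All generic points are conjugate over $k$. Therefore $Z_t(\eta)$ has a unique $d$-dimensional component $W_\eta$ through $\eta$, and
\begin{equation}\label{fib}
W_{\eta'}=W_\eta\quad\text{for $\eta'$ generic on }W_\eta .
\end{equation}

Let $\kappa\subset L$ be the field of functions that are constant on $W_\eta$. It is algebraically closed in $L$. The variety $W_\eta$ corresponds to a prime $\mathfrak z$ of $L\otimes_kL$, where the second factor is the field of coefficients $k(\eta)$.

For $\sigma\in R_\lambda\otimes L$, inequality (\ref{zero}) also holds with $j=\ord_{\mathfrak z}\sigma$. Indeed $k$ is perfect, so some Hasse derivative of order $j$ in the $2n$ variables takes $\sigma$ out of $\mathfrak z$. The derivatives in the second factor preserve $R_\lambda\otimes L$.

\subsection{Estimate of the degree}

Let $\Bbbk\subset L$ be a subfield, $\mathfrak p$ a prime of $L\otimes_k\Bbbk$, and $O$ the regular local ring at $\mathfrak p$. Say that $\mathfrak p$ has {\em width} $a'$ if some elements $\sigma_i\in R_{\lambda_i}\otimes\Bbbk$ with $\ord_{\mathfrak p}\sigma_i\ge a'\lambda_i>0$ generate a $\mathfrak p$-primary ideal of $O$. Since $W_\eta$ is a component of $Z_{t'}(\eta)$, the prime $\mathfrak z$ has width $a$.

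\begin{lemma}\label{series}
Let $\mathfrak p$ have width $a'$, and let $\mathfrak a\supset\mathfrak p^jO$ be an ideal. There are $e_1,\dots,e_l\in R_{j/a'+O(1)}\otimes\Bbbk$ such that the ideals $(e_i,\dots,e_l)+\mathfrak a$ give a composition series of $O/\mathfrak a$. The term $O(1)$ is independent of $j$ and $\mathfrak a$.
\end{lemma}
\pf Choose generators $\tau_i\in R\otimes\Bbbk$ of $\mathfrak pO$, and $N$ with $\mathfrak p^NO\subset(\sigma_i)$. Order the monomials $\sigma^\alpha\tau^\beta$, $|\beta|<N$, first by $|\alpha|$ and then by $|\beta|$. Multiplication by $\mathfrak p$ takes each of them into the ideal generated by the later ones. Discard those that lie in the sum of $\mathfrak a$ and this ideal. The remaining ones are not in $\mathfrak p^jO$, so they satisfy $\sum\alpha_i\lambda_i<j/a'$. \QED

Let $I$ be the kernel of the multiplication map $L\otimes_k\kappa\to L$. It is a maximal ideal.

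\begin{lemma}\label{deg}
Some elements $y_1,\dots,y_d$ among the $x_i$ form a transcendence basis of $L/\kappa$, and $\mu=[L:\kappa(y)]$ is bounded. The ideal of relations of $x_1,\dots,x_{n+1}$ over $\kappa$ is generated in bounded degree. If $a'=\lfloor a/\mu\rfloor\ge1$, then $I$ has width $a'$ and
\[
\limsup_j j^{-d}\dim_\kappa\kappa R_j\le C .
\]
\end{lemma}
\pf Let $h(j)$ be the dimension over $L$ of the image of $R_j\otimes L$ modulo $\mathfrak z$. Multiply lifts of a basis of this image by the elements of Lemma \ref{series} for $\mathfrak a=\mathfrak z^j$. For large $j$ the products lie in $R_{3j}\otimes L$, and they are linearly independent modulo $\mathfrak z^j$. By (\ref{zero}), a nonzero combination of them has multiplicity $\le Cj$ at $\eta$. Hence $h(j)j^{n-d}\le Cj^n$.

Choose $y_1,\dots,y_d$ among the $x_i$, algebraically independent on $W_\eta$. For each other $x_i$, let $Q_i$ be the irreducible polynomial over $k(\eta)$ that relates $y_1,\dots,y_d,x_i$ on $W_\eta$. We make it monic for a fixed monomial order. Since $h(j)\le Cj^d$, its degree is bounded.

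Over $\mathbf K$, the polynomial $Q_i$ is a power of the equation of the projection of $W_\eta$. Its conjugate under $\eta\mapsto\eta'$ is, by (\ref{fib}), the same power of the same equation. So the coefficients of $Q_i$ lie in $\kappa$, and $Q_i(y,x_i)=0$ in $L$. This proves the first assertion. The ideal of relations is a minimal prime of $(Q_i)$, so it is generated in bounded degree \cite{vdd}.

The ring $L\otimes_\kappa L$ has a single minimal prime, because $\kappa$ is algebraically closed in $L$. By dimension this prime is $\mathfrak z$. The local ring there has length $\le\mu$. Thus $\mathfrak z^\mu O_{\mathfrak z}\subset IO_{\mathfrak z}$. Also $((L\otimes\kappa)/I^j)\otimes_\kappa L$ has no embedded primes, so it injects into its localization at $\mathfrak z$.

Expand the elements $\sigma_i$ for $\mathfrak z$ in a $\kappa$-basis of the second factor. Their components lie in $I^{a'\lambda_i}$, and they generate an $I$-primary ideal at $I$. So $I$ has width $a'$.

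Finally repeat the first paragraph with $(\kappa,I)$ in place of $(L,\mathfrak z)$. A nonzero $L$-combination of the products has order $<\mu j$ at $\mathfrak z$. Its multiplicity at $\eta$ is again $\le Cj$, which gives the last estimate. \QED

\subsection{Lifting from the generic fibre}

Let $z_1,\dots,z_{n-d}$ be a separating basis of $\kappa/k$, and put $\xi_i=1\otimes z_i-z_i\otimes1$. Then $(L\otimes\kappa)/I^{[q]}=L[\xi]/(\xi_i^q)$, whose socle is spanned by $\xi^{q-1}=\prod\xi_i^{q-1}$.

\begin{definition}
An element $y\in L$ {\em lifts} to a $k$-subspace $N\subset L$ if $y\in\kappa N$ and, for each $i$, some element of $N\otimes\kappa$ is congruent to $y\xi_i$ modulo $I^2$.
\end{definition}

The congruence for $\sum r_l\otimes a_l$ means that
\begin{equation}\label{jet}
\sum r_la_l=0,\qquad\sum r_l\otimes da_l=y\otimes dz_i\quad\text{in }L\otimes_\kappa\Omega^1_{\kappa/k}.
\end{equation}

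\begin{remark}\label{der}
Suppose that $y\ne0$ and $yh$ lift to $N$, and let $0\ne r_0\in N$. By {\rm(\ref{jet})}, a derivation that kills $N/r_0$ kills the $z_i$, hence $\kappa$, hence $h$. The same argument works in the residue field of a horizontal valuation, provided that $y$ and $r_0$ both have the least value attained on $N$.
\end{remark}

Put $\delta=4n(n+1)/a'$. It can be made as small as we wish by the choice of $t'$.

\begin{lemma}\label{lift}
{\rm(1)} There is $\gamma\in L^*_\Q$ such that, for $q\gg0$, we have $\gamma^{[q]}\in\kappa R_{\delta q}$ and the following holds. For every $k$-subspace $N\subset L$, each element of $\phi^e(\gamma^{[q]}\kappa N)$ lifts to $\phi^e(R_{\delta q}N)$.

{\rm(2)} There is $0\ne J\in\kappa R_C$ such that $\omega_1=\omega/J$ satisfies $\phi_{\omega_1}(\kappa R_\lambda)\subset\kappa R_{\lambda/p+C}$.
\end{lemma}
\pf (1) Apply Lemma \ref{series} to $I^{[q_0]}\supset I^{nq_0}$, where $q_0$ is a large power of $p$. The last element lies in $R_{2nq_0/a'}\otimes\kappa$ and is congruent to $g\xi^{q_0-1}$ for some $g\in L^*$. Apply to it the Hasse derivatives of $\kappa$ of order $<q_0$ in each variable. These preserve $I^{[q_0]}$. For every $|\beta|<q_0$ we obtain an element of the same space with leading form $g\xi^\beta$ at $I$.

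Put $\gamma=g^{(2n+2)/q_0}$. Products of these elements give, for $q\gg0$, elements $\sigma_0,\sigma_i\in R_{\delta q}\otimes\kappa$ with leading forms $\gamma^{[q]}\xi^{q-1}$ and $\gamma^{[q]}\xi^{q-1}\xi_i^q$. They also show that $\gamma^{[q]}\in\kappa R_{\delta q}$. Terms of higher order than these two forms lie in $I^{[q]}$ and $(I^2)^{[q]}$ respectively.

Consider the operator $\tilde\phi=\phi\otimes\phi_{dz}$ on $L\otimes\kappa$. Its $e$-th power maps $(I^l)^{[q]}$ into $I^l$, and $\tilde\phi^e(y\xi^{q-1})=\phi^e(y)$ for $y\in L$. Given $y\in\kappa N$, choose $\tilde y\in N\otimes\kappa$ mapping to it. The elements $\tilde\phi^e(\tilde y\sigma_0)$ and $\tilde\phi^e(\tilde y\sigma_i)$ show that $\phi^e(\gamma^{[q]}y)$ lifts as claimed.

(2) By Lemma \ref{deg}, some elements of $R_C\otimes\kappa$ form a basis of $I/I^2$. Their coefficients in the basis $(\xi_i)$ lie in $\kappa R_C$. Multiplying by the adjugate matrix, we get $\sigma_i\in R_C\otimes\kappa$ with $\sigma_i\equiv J_0\xi_i$ modulo $I^2$, where $0\ne J_0\in\kappa R_C$. Put $J=J_0^{n-d}$.

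The argument of (1), with $q=p$ and $\sigma_0=\prod\sigma_i^{p-1}$, gives
\[
\phi_{\omega_1}(\kappa R_\lambda)=\phi(J^{p-1}\kappa R_\lambda)\subset\kappa\,\phi(R_{\lambda+Cp}).
\]
Now use Lemma \ref{diff}. \QED

\subsection{Use of the gap theorem}

Put $h(w)=\max_{0\le i\le n+1}(-w(x_i))$.

\begin{lemma}\label{fibre}
There are a rational number $\eps=\eps(n,t,\mathcal I)\in(0,1]$ and $u_1\in L^*_\Q$ such that
\[
\Lambda(w)=A_w(\omega)+w(u_1)-\eps h(w)
\]
is nonnegative for all horizontal valuations, and $\Lambda(\ord_E)\ge1-\Delta_E$ for all horizontal prime divisors $E$ on $X$.
\end{lemma}
\pf We may assume $d\ge1$. By Lemmas \ref{deg} and \ref{lift}, the spaces $\kappa R_j$ and the form $\omega_1$ satisfy the three conditions for a frame, with bounded size.

We first bound the locus where elements of $R$ have poles. Let $\bar B=\sum\kappa[y]b_i$ be the integral closure of $\kappa[y]$ in $L$. Let $E$ be a prime divisor of $\operatorname{Spec}\bar B$ at which some element of $R$ has a pole. Then we can choose $0\ne c_0\in R$ such that all $c_0b_i\in R$ and $c_0\omega_1$ has a pole at $E$.

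The module $c_0\omega_1\mathcal O_E$ contains a form with a simple pole that is fixed by $\mathcal C$. Also $\mathcal O_E$ is generated over $\mathcal O_E^q$ by the elements $a_0b_iy^\alpha$, with $a_0\in\kappa$ and $\alpha<q$. Hence $g\omega_1$ has a pole at $E$ for some $g=\phi_{\omega_1}^e(c_0a_0b_iy^\alpha)$. For $q\gg0$ we have $g\in\kappa R_C$, with $C$ independent of $E$.

The poles of $\omega$ are among those of the $x_i$. So $E$ is a zero of $J$ or a pole of a general element of $R_C$. By the estimate in Lemma \ref{deg}, each of these two functions satisfies an equation of bounded degree over $\kappa[y]$. Therefore there is $0\ne f\in\kappa[y]$ of bounded degree such that $s_0$ and $J$ are units in $\bar B[1/f]$.

Let $f_1=h$, and let $f_2,\dots,f_r$ be given by Lemma \ref{num} in the Appendix. By part (1) of that lemma,
\[
A_w(\omega)+\frac{w(s_0)-h(w)}{m_0}=A_w(\omega_1)+\sum c_if_i(w),\qquad c_1=-\frac1{m_0}.
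\]
Each $m_0D+\dv(s_0x_i)$ is effective and $\R$-Cartier. So, for divisorial $w$, the left side is at least the log discrepancy of $(X,\Delta)$ at $w$. This is nonnegative, and it equals $1-\Delta_E$ for a prime divisor $E$ on $X$.

Theorem \ref{gap} gives a new solution with $c_1\le-2\eps$. Part (2) of Lemma \ref{num} gives $u_1$ with $w(u_1)\ge\sum_{i\ge2}c_if_i(w)-\eps h(w)$. \QED

\subsection{Positivity result}

Since $P$ is big, we can choose a $\Q$-divisor $P'\sim_\Q P$ with $P'\ge P/2$ and arbitrarily large support. We arrange that $U'=X\setminus\Supp P'$ is smooth and affine, that $\mathcal O(U')$ contains the $z_i$ and generators of the field $\kappa$, and that powers of $\gamma$ and $u_1$ are units on $U'$. By (\ref{theta}) we may write
\[
P'=mK_X+\Theta+\dv s,\qquad s\in L^*_\Q .
\]
Put $R'_\lambda=H^0(\lambda P')$, so that $R_\lambda\subset R'_{2\lambda}$. The ring $B=\kappa\,\mathcal O(U')$ is a localization of $\mathcal O(U')$, hence simple. The norm
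\[
\psi(g)=-\inf\{\lambda\ge0\mid g\in\kappa R'_\lambda\}\qquad(0\ne g\in B)
\]
has finite level, by (\ref{basic}) and the equality $\kappa=\sum_{\beta<q}\kappa^qz^\beta$. We extend $\hat\psi$ to rational powers by homogeneity. Put
\[
u=\gamma s^{-1/m},\qquad u_q=\gamma^{[q]}(s^{-1/m})^{[q]},\qquad\delta_1=2\delta+(2n+5)/m .
\]
The next lemma plays the part of the subadjunction theorem.

\begin{lemma}\label{pos}
We have $\hat\psi(uu_1x_i^\eps)\ge-\delta_1$ for $0\le i\le n$.
\end{lemma}
\pf Apply Lemma \ref{peak} to a power of $uu_1x_i^\eps$. We get a horizontal valuation $v$ with property (P). It suffices to show that
\begin{equation}\label{goal}
v(uu_1)-\eps h(v)\ge-\delta_1 .
\end{equation}
If $A_v(\omega)-v(u)\le\delta_1$, this follows from $\Lambda(v)\ge0$. Otherwise $v$ is nontrivial, and there are $g_1\in L$ and $\rho>0$ with
\[
\phi(g_1)=1,\qquad v(g_1)/(p-1)-v(u)>\delta_1+4\rho .
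\]
We show that in this case $v$ is a multiple of $\ord_E$ for a prime divisor $E$ on $X$.

Let $N$ be a positive integer with $NP'$ integral. For $j\in N\Z$, Lemmas \ref{lift} and \ref{round} show that for $q\gg0$
\begin{equation}\label{star}
\text{every element of }\phi^e(u_q\,\kappa R'_{(j-\delta_1)q})\text{ lifts to }R'_j .
\end{equation}
Indeed, the divisor that occurs in Lemma \ref{round} is $(\delta_1-2\delta-1/m)P'+\Theta/m$.
\smallskip

{\bf Claim.} {\em Let finitely many pairs $(g,l)\in L^*\times N\Z$ with $v(g)+l>-\rho$ be given, and let $0<\rho'<\rho$. There are $y\in L^*$ and $j\in N\Z$ such that $|v(y)+j|<\rho'$ and each $yg$ lifts to $R'_{j+l}$.}
\smallskip

Each $G_q=g^qg_1^{(q-1)/(p-1)}/u_q$ is a product of $q$ elements of a finite set $H$ independent of $q$. Apply (P) to $H$ with a very small error. By Dirichlet's theorem, a power $y$ of the resulting element, with exponent at most $N/\rho'+1$, satisfies $|v(y)+j|<\rho'$ for some $j\in N\Z$. It still satisfies (P) with error less than $\rho$. For $q\gg0$ we obtain
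\[
\frac{\psi(y^qG_q)}q\ge v(yg)+\frac{v(g_1)}{p-1}-v(u)-\rho-o(1)>-(j+l-\delta_1).
\]
By (\ref{iter}), $\phi^e(u_qy^qG_q)=yg$. So the Claim follows from (\ref{star}).
\smallskip

In the Claim we have $v(yg)\ge-j-l$, because $v\ge\psi$. Letting $\rho'\to0$, we see that the group $v(L^*)+N\Z$ does not meet $(-\rho,0)$. So $v$ is discrete, and it is divisorial by Lemma \ref{div}. It also follows that $v(y)=-j$ in the Claim.

Apply the Claim with $l=0$, and with $g$ running through $1$ and lifts of generators of the residue field of $v$. Choose $r_0\in R'_j$ of value $-j$. By Remark \ref{der}, no nonzero derivation of the residue field kills the residues of $R'_j/r_0$. These residues therefore have transcendence degree $n-1$ over $k$.

Consider the ring $\mathcal R=\bigoplus_{l\ge0}R'_{lN}T^l$, with fraction field $L(T)$. It is the intersection of $L[T]$ with the rings of the Gauss extensions of the $\ord_E$, $E\subset X$, in which $T$ has value $NP'_E$. So it is a Krull domain, and its localizations at primes of height one occur among the defining valuation rings \cite[Theorem 12.3]{mat}.

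Let $\mathfrak p$ be the centre on $\mathcal R$ of the Gauss extension of $v$ in which $T$ has value $N$. Then $\mathcal R/\mathfrak p$ has transcendence degree $n$, so $\mathfrak p$ has height one. Since $v$ is nontrivial on $L$, we conclude that $v=\ord_E/P'_E$ for a prime divisor $E$ on $X$.

Finally, Lemma \ref{fibre}, (\ref{theta}) and $S\le2P'$ give
\[
\ord_E(u_1s^{-1/m})-\eps h(\ord_E)\ge\frac{\Theta_E-P'_E}m-\Delta_E\ge-\frac{2n+5}mP'_E .
\]
Together with $v(\gamma)\ge-2\delta$, this proves (\ref{goal}). \QED

Put $\vartheta=2\delta+(n+2)\delta_1/\eps$ and $G=\vartheta P'$.

\begin{lemma}\label{final}
If $M$ is an integral divisor and $M-K_X-G$ is big, then $|M|$ defines a generically finite separable map. Moreover $K_X+2G$ is big.
\end{lemma}
\pf Put $f=(uu_1)^{(n+1)/\eps}$. By Lemma \ref{pos}, for $q\gg0$,
\[
f^{[q]}x^\alpha\in\kappa R'_{(\vartheta-2\delta)q}
\]
for all monomials $x^\alpha$ in $x_1,\dots,x_n$ of degree $\le(n+1)q$. By Lemmas \ref{lift} and \ref{round}, there is $u'\in L^*_\Q$ such that the elements
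\[
\phi^e(u'^{[q]}\gamma^{[q]}f^{[q]}x^\alpha)
\]
lift to $H^0(M)$ for $q\gg0$. One of them with $\alpha<q$, say $y$, is nonzero. Then $yx_1,\dots,yx_n$ are also among them. By Remark \ref{der}, no nonzero derivation of $L$ kills the ratios of sections of $M$. This is the first assertion.

Let $\tau>0$ be the supremum of the $\tau'$ for which $\tau'K_X+G$ is big. Suppose that $\tau<1$. By Dirichlet's theorem there are integers $i\ge1$ and $j\ge2$ such that $jG$ is integral and $j\tau\le i<j\tau+1-\tau$. Then $(i-1)K_X+(j-1)G$ is big. By the first assertion, $iK_X+jG$ is big. Since $i/j\ge\tau$ and bigness is open, this is impossible. So $\tau\ge1$. \QED

\subsection{Completion of the proof of Theorems 1.1 and 1.2}

Write $G_1\preceq G_2$ if $G_2-G_1+A$ is big for every ample $\Q$-divisor $A$. Let $b$ be the least positive element of $\mathcal I$. The constants $c_1,\dots,c_4$ below depend only on $n$ and $\mathcal I$.

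From $K_X+(n+1)P_0\ge0$ we get $bS\le D-K_X\preceq(n+2)m_0D$. Hence $G\preceq c_1\vartheta m_0D$. Lemma \ref{final} improves the estimate for $S$ to $bS\preceq D+2G$. So, with $\lambda=\vartheta m_0+1$,
\[
K_X+S+G\preceq c_2\lambda D .
\]
Also $\lfloor m'D\rfloor\ge m'D-S$ for every $m'$. Let $m_1$ be the least integer greater than $c_2\lambda$. By Lemma \ref{final}, $|\lfloor m_1D\rfloor|$ is generically finite and separable. By Lemma \ref{bir},
\begin{equation}\label{end}
|\lfloor m'D\rfloor|\text{ is birational for every }m'\ge c_3\lambda .
\end{equation}
Since $m\ge m_0$, the definition of $\vartheta$ and the minimality of $m_0$ give
\[
m_0\le c_3\lambda+1\le c_4(\delta m_0+1)/\eps .
\]
The number $\eps$ and the bound for $\mu$ do not depend on $t'$. We now fix $t'$ so large that $a\ge t$, $a'\ge1$ and $\delta\le\eps/(2c_4)$. Then $m_0\le2c_4/\eps$, and hence $c_3\lambda\le2c_4/\eps$. By (\ref{end}), Theorem \ref{main} holds in positive characteristic, with a constant independent of $p$.

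Now let $k$ have characteristic zero, and fix $m'\ge\nu$. Pass to a log resolution and give the exceptional divisors coefficient one. This does not change the sections of $\lfloor m'D\rfloor$. Spread the pair out over a finitely generated $\Z$-algebra. A general geometric closed fibre is log smooth, with big log canonical divisor. Its sections of $\lfloor m'D\rfloor$ are the reductions of those in characteristic zero, and they define a map of the same degree. So the theorem holds in characteristic zero as well.

A birational linear system has volume at least one, so Theorem \ref{volume} follows. \QED

\section{Groups of automorphisms}

The following bound extends that of \cite{hmx1} to tame groups in every characteristic. The deduction from the volume bound is the one used there.

\begin{theorem}
There is a constant $c_n$, depending only on $n$, with the following property. Let $X$ be a smooth projective $n$-fold of general type over an algebraically closed field $k$. Let $G\subset\operatorname{Aut}(X)$ be a finite group whose order is invertible in $k$. Then $|G|\le c_n\vol(K_X)$.
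\end{theorem}
\pf The quotient map $\pi:X\to Y$ is tamely ramified along every divisorial valuation. So $K_X=\pi^*(K_Y+\Delta)$, where $(Y,\Delta)$ is log canonical and the coefficients of $\Delta$ have the form $1-1/r$. Apply Theorem \ref{volume} to $\vol(K_Y+\Delta)=\vol(K_X)/|G|$. \QED

\begin{remark}
The Hermitian curves show that the assumption on $|G|$ cannot be dropped.
\end{remark}

\section{Appendix}

\subsection{Approximation by divisorial valuations}

{\bf Proof of Lemma \ref{dense}}.
Let $\theta=\bigwedge dh_i/h_i\ne0$ and $\partial_i=h_i\,\partial/\partial h_i$. We have $\phi_\theta(g)^p=\prod_i(1-\partial_i^{p-1})g$. So, for any valuation $v$ and $\rho\ge0$,
\begin{equation}\label{kahler}
v(\partial_ig)\ge v(g)-\rho\ \text{ for all }i,g\quad\Longrightarrow\quad A_v(\theta)\le n\rho .
\end{equation}

Since $\phi_\theta(1)=1$, we have $w(\omega/\theta)\le A_w(\omega)<\infty$. Choose $h$ so that $w(\omega/\theta)$ is within $\eps'$ of its supremum. Replacing $h_i$ by $g$ multiplies $\theta$ by $\partial_ig/g$. So (\ref{kahler}) gives $A_w(\theta)\le n\eps'$.

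In the expansion $g=\sum g_\alpha^qh^\alpha$ we have $g_\alpha=\phi_\theta^e(gh^{-\alpha})$. Hence every term has value $\ge w(g)-qn\eps'$. Let $\tau:L\to L[[T_1,\dots,T_n]]$ be the Taylor homomorphism with $\tau(h_i)=h_i(1+T_i)$. For $\beta\ne0$, take the least $q>\max\beta_i$. We see that the coefficient of $T^\beta$ in $\tau(g)$ has value $\ge w(g)-pn\eps'|\beta|$.

Scale so that $\zeta$ has rational values, and fix a rational $\rho$ with $pn\eps'<\rho<2pn\eps'$. Let $w_\rho$ be the Gauss valuation on $L(T)$ with $w_\rho(T_i)=\rho$. Then $\tau$ takes values in the completion of $L(T)$, and
\begin{equation}\label{close}
w_\rho(\tau g-g)>w(g)\qquad(g\in L^*).
\end{equation}
Enlarge $H$ so that it contains $\omega/\theta$, a uniformizer $\pi$ of $\zeta$, and generators of a normal affine model on which $\zeta$ is centred at a divisor.

Write $L=k(h,y)$, and let $F(h,\cdot)$ be the minimal polynomial of $y$. Then $\tau y$ is a simple root of $F(h(1+T),\cdot)$. Take a truncation $Y\in L[T]$ very close to $\tau y$. Hensel's condition for $Y$ holds, with enough precision to imply (\ref{close}) for $g\in H$. This amounts to finitely many strict inequalities between values of elements of $L$.

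These inequalities also hold for some divisorial extension $w''$ of $\zeta$. Indeed, two-sided rational bounds on finitely many values are imposed by a finitely generated $O_\zeta$-subalgebra of $O_w$ with fraction field $L$. We take for $w''$ a component of $\pi=0$ on its normalization.

Hensel's lemma gives a root near $Y$ in the completion of $(L(T),w''_\rho)$. It defines an embedding $\tau'$ of $L$ with $\tau'(h_i)=h_i(1+T_i)$, which satisfies (\ref{close}) for $w''$ and $g\in H$. Put $w'=w''_\rho\circ\tau'$.

Then $w'=w''$ on $H$. It has the same centre as $\zeta$ on the chosen model and the same value at $\pi$, so it extends $\zeta$. It is divisorial, being a nontrivial restriction of a divisorial valuation of a finite extension of $L(T)$. Finally $\tau'\partial_i=(1+T_i)(\partial/\partial T_i)\tau'$, so (\ref{kahler}) gives $A_{w'}(\theta)\le n\rho$. Hence $A_{w'}(\omega)\le w''(\omega/\theta)+n\rho$. This is less than $A_w(\omega)+\eps$ if $\eps'$ is small and $w''$ is close to $w$. \QED

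\subsection{Numerically trivial divisors}

\begin{lemma}\label{num}
Let $\kappa$ be any field. Let $L=\kappa(x_1,\dots,x_{n+1})$ have transcendence degree $d\ge1$ over $\kappa$, with ideal of relations generated in degree $\le V$. Let $0\ne f\in\kappa[x]$ have degree $\le V$. For valuations $w$ trivial on $\kappa$, put $h(w)=\max(0,-w(x_1),\dots,-w(x_{n+1}))$. There are functions
\[
f_i(w)=\min_{u\in W_i}w(u)-\min_{u\in W_i'}w(u),\qquad W_i,W_i'\subset\kappa[x]\setminus\{0\}\quad(2\le i\le r),
\]
where $r$ and the sizes and degrees of the sets are bounded in terms of $n,V$, such that:
\begin{enumerate}
\item[\rm(1)] if $g$ and $g^{-1}$ are integral over $\kappa[x,1/f]$, then $w\mapsto w(g)$ is a linear combination of the $f_i$;
\item[\rm(2)] for all real $c_i$ and $\eps>0$, there is $u\in L^*_\Q$ with $w(u)\ge\sum c_if_i(w)-\eps h(w)$ for all $w$.
\end{enumerate}
\end{lemma}
\pf Let $F\subset\mathbf P^{n+1}_\kappa$ be the closure of $\operatorname{Spec}\kappa[x]$. By de Jong \cite[Theorem 4.1 and Remark 4.2]{dj}, there is an alteration $Y\to F$ with $Y$ projective, smooth and geometrically integral over a finite extension of $\kappa$. Let $H$ be the pullback of the hyperplane at infinity, and let $A$ be an ample divisor on $Y$.

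Let $E_j$ be the prime divisors of $Y$ that lie over $f=0$ or over infinity. A combination $D$ of the $E_j$ is numerically trivial if and only if
\[
DA^{d-1}=0\qquad\text{and}\qquad DE_jA^{d-2}=0\ \text{ for all }j,
\]
the second condition being omitted when $d=1$ \cite[Theorem 9.6.3]{kl}. Choose a basis $D_2,\dots,D_r$ of the integral solutions. Replace $A$ by a multiple such that $|A|$ and all $|A+D_i|$ are free.

Extend $w$ to a valuation $\bar w$ of $\bar L$. For a divisor $D$ on $Y$ put $f_D(w)=\sum_\sigma(\bar w\circ\sigma)(D)$. The sum is over the $L$-embeddings of the function field of $Y$ in $\bar L$, each counted with the inseparable degree.

If $|D|$ is free and $(g_l)$ is a basis of $H^0(D)$, then $-f_D(w)$ is the least value of a coefficient of the norm of $\sum T_lg_l$, by Gauss's lemma. So $f_i=f_{D_i}=f_{A+D_i}-f_A$ has the required form, after clearing denominators.

In (1), the divisor of $g$ on $Y$ is a combination of the $D_i$. In (2), put $N=\deg(Y/F)$. The divisor $(\eps/N)H-\sum c_iD_i$ is big, so it becomes effective after adding some $\dv u'$. We take for $u$ the norm of $u'$.

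It remains to prove the bounds. If they failed along a sequence of examples, pass to an ultraproduct of the fields $\kappa$. We obtain an integral variety $F$ and a polynomial $f$ over it \cite{vdd}, and we make the construction above for them. It involves finitely many polynomials, so it specializes to almost all members of the sequence. Integrality of $Y$ and of the $E_j$ is preserved by \cite{vdd}. So are smoothness, degrees, intersection numbers, freeness and norms. This gives a common bound for almost all members, a contradiction. \QED

\end{document}
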